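\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Sing}{{\mathcal S}}
\newcommand{\Nb}{{\mathcal N}}
\newcommand{\Pa}{{\mathcal P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\der}{{\mathrm d}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title{First order accuracy of the thresholding scheme through
singularities of mean curvature flow.
Application to mean convex fronts and to generic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The thresholding scheme of Merriman, Bence and Osher is a Lie splitting of the Allen--Cahn equation with an infinitely stiff reaction. It is known to approximate mean curvature flow to first order in the time step $h$ while the flow is smooth, and to converge without a rate afterwards. We prove that first order accuracy survives singularities that have mean convex neighborhoods. At all times, the points assigned to the wrong phase lie within $O(h\log(1/h))$ of the space-time track of the exact flow. Away from the singular points they lie within $O(h)$, even after changes of topology. A shrinking sphere shows that the logarithm cannot be removed. The proof combines an exact representation of the local error and the regularizing effect of the heat equation with a new supersolution of the linearized flow, built from the inscribed radius. The estimate applies in two settings: all smooth compact mean convex sets, in any dimension; and all flows with only spherical and neck singularities, which include the flows of a $C^\infty$-dense set of surfaces in $\R^3$.
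\end{abstract}

\subsubsection*{Keywords}
Operator splitting, thresholding, error bounds, mean curvature flow, singularities

\subsubsection*{AMS subject classifications}
65M15, 65M12, 53E10, 35K93, 35D40

\section{Introduction}

The thresholding scheme \cite{MBO} moves the boundary of a set by two elementary operations. The characteristic function of the set is diffused during a time $h$, and the result is rounded to $0$ or $1$. This is the Lie splitting of the Allen--Cahn equation in the limit where the reaction reaches its equilibria within each step. Its main attraction is that a front may pinch off or disappear without any special treatment. The accuracy of the scheme after such events is therefore a basic question.

Convergence for all times to the level set flow of \cite{CGG,ES} was proved by Evans \cite{Evans} and by Barles and Georgelin \cite{BG}, without a rate. A variational convergence theory was developed in \cite{LO}. Fuchs and Laux \cite{FL} established strong convergence for mean convex sets, and \cite{KL} studies strong convergence of the related median filter. Error bounds, on the other hand, have required a smooth flow. Ishii \cite{Ishii} obtained the order $O(h)$ before the first singular time and showed on a circle that it is optimal. Swartz and Yip \cite{SY} gave a quantitative proof for smooth flows that avoids the comparison principle. For the double obstacle phase field model with interface width $\varepsilon$, the error is $O(\varepsilon^2)$ while the flow is smooth \cite{NPV}. The bound available past singularities is $O(\varepsilon)$, under a nondegeneracy condition \cite{NV}, so half of the order is lost. Splitting errors at finite stiffness are studied in \cite{LQTW}.

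To our knowledge it has remained open whether thresholding is still of first order once a singularity has formed. There are two obstacles. One step misplaces a front of curvature $H$ by about $h^2H^3$, and this expansion is meaningless when $H$ reaches $h^{-1/2}$. Every singularity thus puts the scheme in a non-asymptotic regime, however small $h$ is. Moreover, errors are propagated by a linear equation whose potential, the squared curvature, is unbounded. Gronwall's lemma is then of no use.

We show here that the order is retained, up to a logarithm that is present only near the singular points. The assumption is that each singularity has a neighborhood in which the front moves in one direction, with the usual curvature estimates. For a mean convex initial set, with exact arrival time $u$ and numerical arrival time $u_h$, the result reads
\[
|u_h(x)-u(x)|\le Ch\log\Bigl(2+\frac1{|\nabla u(x)|+\sqrt h}\Bigr).
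\]
For a ball this is sharp at every scale between $\sqrt h$ and $1$.

We write the local error in the form used by Descombes, Duarte, Dumont, Laurent, Louvet and Massot \cite{DDDLLM} for stiff reaction-diffusion equations. They write the splitting error exactly in terms of the Lie bracket $f''(u)|\nabla u|^2$, transported by the derivative of the exact flow. They then use the regularizing effect of the heat equation to obtain alternative bounds outside the asymptotic regime. We replace their nonlinearity by a jump that the heat equation has already smoothed. The resulting formula appears in two local estimates, one for small curvature and one valid for any curvature. The main new step is to control the transport of these errors through a singularity. We do this with a function of the inscribed radius, relying on a gradient term found by Brendle \cite{Brendle} in the noncollapsing estimate of Andrews \cite{Andrews}.

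Section \ref{sec:theory} contains the error analysis, and its main result is Theorem \ref{th:main}. Section \ref{sec:convex} treats mean convex fronts and proves sharpness. Section \ref{sec:neck} treats flows with spherical and neck singularities. The inequality for the inscribed radius is proved in Appendix \ref{app}.

\section{Analysis of thresholding errors through singularities}\label{sec:theory}

We first fix the setting and give the error formula. We then estimate local errors, their propagation, and finally the global error.

\subsection{Setting and error formula}

Let $N\ge2$, and let $K_0\subset\R^N$ be a compact domain with smooth boundary $\Gamma_0$. We write $X^t=e^{t\Delta}$ for the heat semigroup in any dimension. The scheme is
\begin{equation}\label{scheme}
E_0=K_0,\qquad E_{n+1}=\{X^h\one_{E_n}\ge1/2\}.
\end{equation}
Throughout, $\xi$ is a centered Gaussian vector with covariance $2hI$, so that $X^h\one_E(x)=\Prob(x+\xi\in E)$. The standard normal distribution function is $\Phi$. Set
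\[
F[v]=\Delta v-\frac{D^2v(\nabla v,\nabla v)}{|\nabla v|^2}.
\]

Let $K_t^+$ and $K_t^-$ be the level set flows \cite{CGG,ES} of $K_0$ and of the closure of its complement. They are the sets $\{\pm v(t,\cdot)\ge0\}$, where $v$ is the viscosity solution of $v_t=F[v]$ with initial datum positive inside $K_0$ and negative outside. The front is $\Gamma_t=K_t^+\cap K_t^-$, and its space-time track $\M=\{(t,x):x\in\Gamma_t\}$ is compact. We use two classical facts, for $\sigma=\pm$.
\begin{itemize}
\item[(B)] If the open ball $B(c,r)$ misses $K_t^\sigma$, then $B(c,\sqrt{r^2-2(N-1)s})$ misses $K^\sigma_{t+s}$ \cite{ES}.
\item[(D)] Before the extinction of $K^\sigma$, the function $d(t,x)=\dist(x,K_t^\sigma)$ is lower semicontinuous, and $d_t-\Delta d\ge0$ in $\{d>0\}$ in the viscosity sense \cite{ESS}.
\end{itemize}

A point of $\M$ is \emph{regular} if near it $\Gamma_t$ is a smooth mean curvature flow with $K_t^+$ and $K_t^-$ on opposite sides. The other points form the compact singular set $\Sing\subset\{t>0\}$. Our assumption is the following.
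\begin{itemize}
\item[(A)] Each singular point has a neighborhood $I\times B$, with $I$ an interval and $B$ a ball, and a function $u\in C^{1,1}(B)$ with values in $I$, such that in $I\times B$ one of the sets $K_t^\pm$ is $\{u\ge t\}$ and the other is $\{u\le t\}$. Where $\nabla u\ne0$, the function $u$ is smooth and
\begin{equation}\label{scale}
|D^ku|\le C_k|\nabla u|^{2-k},\qquad k\ge2.
\end{equation}
\end{itemize}
We call $I\times B$ a chart, and we fix finitely many charts covering $\Sing$. In a chart, singular points correspond to critical points of $u$. At the other points $F[u]=-1$, and the mean curvature is $H=1/R$, where $R=|\nabla u|$. Assumption (A) is verified in Sections \ref{sec:convex} and \ref{sec:neck}.

\begin{theorem}\label{th:exact}
Let $V(t,r)$ and $d(t,x)$ be $C^1$ in $t\in[0,h]$ and $C^2$ in the other variable, with bounded derivatives. Then
\begin{equation}\label{exact}
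X^h\bigl[V(0,d(0))\bigr]-V(h,d(h))
=\int_0^hX^{h-t}\bigl[V_{rr}|\nabla d|^2-V_t-V_r(d_t-\Delta d)\bigr]\,\der t,
\end{equation}
where the derivatives of $V$ are evaluated at $(t,d(t,\cdot))$.
\end{theorem}
\begin{proof}
Differentiate $X^{h-t}[V(t,d(t))]$ with respect to $t$ and integrate over $[0,h]$.
\end{proof}

The term $V_{rr}|\nabla d|^2$ is the Lie bracket of $\Delta$ and $V$ used in \cite{DDDLLM}. If $V$ is independent of $t$ and $d$ solves the heat equation, it is the only term left. If $V$ solves the heat equation and $d$ is a distance function, it cancels $V_t$, and the remaining term has a sign. The second choice is also behind the arguments of \cite{ESS,Evans,SY}.

\subsection{Local errors}

The first estimate concerns the asymptotic regime. Its order is classical; we need it in a scale invariant form.

\begin{theorem}\label{th:smooth}
For $M\ge1$ there are $c,C>0$, depending only on $N$ and $M$, with the following property. Let $v\in C^4(B(x,r))$ satisfy $|\nabla v(x)|\ge r/M$ and $|D^kv|\le Mr^{2-k}$ for $1\le k\le4$. If $h\le cr^2$, then
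\[
\Prob\Bigl(|\xi|<r,\ \ v(x+\xi)\ge v(x)+hF[v](x)-\frac{Ch^2}{r^2}\Bigr)>\frac12.
\]
\end{theorem}
\begin{proof}
We may assume $r=1$, $x=0$, $v(0)=0$ and $\nabla v(0)=-pe_N$ with $1/M\le p\le M$. Let $s=hF[v](0)-Ch^2$. We require $Ch\le1$, so that $s=O(h)$. The constants in $O(\cdot)$ below are then independent of $C$.

In a fixed cylinder around $0$ we have $\{v\ge s\}=\{y_N\le f(y',s)\}$, with $f$ bounded in $C^4$. At $(0,0)$,
\[
f=0,\qquad\nabla'f=0,\qquad f_s=-1/p,\qquad\Delta'f=F[v](0)/p.
\]
Let $g$ be $f(\cdot,s)$ multiplied by a fixed cutoff equal to $1$ near $0$. Then
\[
X^hg(0)=g(0)+h\Delta g(0)+O(h^2)=Ch^2/p+O(h^2),
\]
and for $0\le t\le h$,
\begin{equation}\label{gbounds}
|X^tg(y')|+|\nabla X^tg(y')|^2=O(h+|y'|^2).
\end{equation}

Up to an exponentially small error, the probability to be estimated is at least $\Prob(\xi_N\le g(\xi'))=X^h[V(g)](0)$, where $V(r)=\Phi(r/\sqrt{2h})$. This $V$ is the jump smoothed by the heat equation, and $|V''(r)|=O(|r|h^{-3/2})$. Formula \eqref{exact} with $d=X^tg$ gives
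\[
X^h[V(g)](0)=V(X^hg(0))+\int_0^hX^{h-t}\bigl[V''(X^tg)|\nabla X^tg|^2\bigr](0)\,\der t.
\]
By \eqref{gbounds} the integral is $O(h^{3/2})$. The probability is therefore at least
\[
\frac12+\frac{Ch^{3/2}}{p\sqrt{4\pi}}-O(h^{3/2}),
\]
which exceeds $1/2$ if $C$ is large.
\end{proof}

The second estimate requires no bound on the curvature. From now on
\[
\rho=10\sqrt{h\log(1/h)}.
\]

\begin{theorem}\label{th:rough}
Let $h$ be small, depending only on $N$. If $t\ge0$ and $\dist(x,K^\sigma_{t+h})\le\rho$, then
\[
\Prob\bigl(|\xi|\le\rho,\ \ \dist(x+\xi,K^\sigma_t)\le\rho+h^2\bigr)>\frac12.
\]
\end{theorem}
\begin{proof}
Let $V_0$ be continuous and nonincreasing, equal to $1$ on $(-\infty,\rho+h^2/2]$ and to $0$ on $[\rho+h^2,\infty)$. For $0\le s\le h$ put
\[
V(s,\cdot)=X^sV_0,\qquad d(s,\cdot)=\dist(\cdot,K^\sigma_{t+s}),\qquad z(s,\cdot)=X^s[V_0(d(0,\cdot))].
\]
Let $\epsilon=\Prob(|\xi|>\rho/2)$. Since $\E\,e^{|\xi|^2/8h}=2^{N/2}$, we have $\epsilon\le2^{N/2}h^3$.

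If $d(s,y)=0$, then $d(0,y)\le\sqrt{2(N-1)h}\le\rho/2$ by (B), so $z(s,y)\ge1-\epsilon$. In $\{d>0\}$ the function $V(s,d)$ is a viscosity subsolution of the heat equation. Indeed, $V_r<0$ for $s>0$, so a smooth function touching it from above has the form $V(s,\psi)$ with $\psi$ touching $d$ from below. At the contact point $|\nabla\psi|=1$, and $\psi_s-\Delta\psi\ge0$ by (D). Thus the bracket in \eqref{exact} cancels $V_s$, and
\[
(\partial_s-\Delta)V(s,\psi)=V_r(\psi_s-\Delta\psi)\le0.
\]

It follows that the positive part of $V(s,d)-\epsilon-z$ is a bounded upper semicontinuous subsolution in $(0,h)\times\R^N$ that vanishes at $s=0$. Hence it vanishes identically. By (B), $\limsup_{s\uparrow h}d(s,x)\le\rho$, and so
\[
z(h,x)\ge V(h,\rho)-\epsilon\ge\Prob(\xi_1\le h^2/2)-\epsilon\ge\tfrac12+ch^{3/2}-\epsilon.
\]
The restriction $|\xi|\le\rho$ costs at most another $\epsilon$.
\end{proof}

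Notice that Theorem \ref{th:rough} concerns the front displaced by $\rho$, which is much larger than $h$. We can afford this displacement only where the front is fast, that is, near $\Sing$.

\subsection{Propagation of errors near a singularity}

We work in a chart, at regular points. Let $\nu=-\nabla u/R$, let $A$ be the second fundamental form with respect to $\nu$, and let $\partial_t=-H\nu\cdot\nabla$ be the derivative along the normal trajectories. The linearization of $-F$ at $u$ is
\begin{align}
\Pa\psi&=-\Delta\psi+D^2\psi(\nu,\nu)+2\,\frac{\nabla_\Gamma R\cdot\nabla_\Gamma\psi}{R}\nonumber\\
&=\partial_t\psi-\Delta_\Gamma\psi-2\nabla_\Gamma\log H\cdot\nabla_\Gamma\psi.\label{linear}
\end{align}
The second line follows from $\Delta\psi=\Delta_\Gamma\psi+H\nu\cdot\nabla\psi+D^2\psi(\nu,\nu)$. It shows that $\Pa$ is a parabolic operator on the regular part of $\M$, independent of the chart.

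By Theorem \ref{th:smooth}, the scheme perturbs the equation $F[u]=-1$ by $O(hH^2)$. We therefore need a supersolution of $\Pa\psi=H^2$ that grows only like $\log H$. It will be a multiple of the logarithm of the following function.

\begin{theorem}\label{th:weight}
Assume {\rm(A)}. There are $\gamma\in(0,1)$ and a smooth function $\omega$ on the regular part of a neighborhood of $\Sing$ in $\M$ such that, as a function of $x$ in each chart,
\begin{equation}\label{omega}
\Pa\omega=R^{-2-\gamma},\qquad c_1R^{-\gamma}\le\omega\le C_1R^{-\gamma},\qquad|D^k\omega|\le CR^{-\gamma-k}\quad(k\le4),
\end{equation}
with positive constants $c_1,C_1,C$.
\end{theorem}
\begin{proof}
Let $1/\mu(x)$ be the radius of the largest open ball contained in $\{u>u(x)\}$ with $x$ on its boundary. Since $u\in C^{1,1}$ and $\mu$ dominates the principal curvatures,
\begin{equation}\label{noncollapse}
\frac{H}{N-1}\le\mu\le CH.
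\end{equation}
Near $\Sing$ these balls are small and stay in the chart. So $\mu$ is well defined on the regular part $\mathcal O$ of an open neighborhood of $\Sing$ in $\M$. In Appendix \ref{app} we show that $\mu$ is upper semicontinuous, and that any smooth $\phi$ touching $\mu$ from above satisfies, at the contact point,
\begin{equation}\label{brendle}
Q:=-\frac{\partial_t\phi-\Delta_\Gamma\phi-|A|^2\phi}{\phi}\ge\frac2N|\nabla_\Gamma\log\phi|^2.
\end{equation}

We claim that for $\lambda\ge2N$ large, and then $\gamma$ small,
\[
\omega_0=\exp\bigl(\gamma(\log\mu-\lambda\mu/H)\bigr)
\]
is a viscosity supersolution of $\Pa\omega_0\ge cH^{2+\gamma}$. By \eqref{noncollapse}, $\omega_0$ is comparable to $H^\gamma$ and is a strictly decreasing function of $\mu$ in the relevant range. It is thus lower semicontinuous. A smooth function touching it from below has the form $e^{\gamma\psi}$, where $\psi=\log\phi-\lambda\phi/H$ and $\phi$ touches $\mu$ from above.

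Put $g=\phi/H$, $p=\nabla_\Gamma\log\phi$ and $q=\nabla_\Gamma\log H$. The equation $\partial_tH=\Delta_\Gamma H+|A|^2H$ and \eqref{linear} give
\[
\Pa g=-gQ,\qquad\Pa\log\phi=|A|^2-Q+|p|^2-2p\cdot q.
\]
At the contact point $\lambda g-1\ge\lambda/(2N)$. Also $|A|^2\ge H^2/N$, and $|q|\le CH$ because $R$ is Lipschitz. By \eqref{brendle},
\begin{align*}
\Pa\psi&=|A|^2+(\lambda g-1)Q+|p|^2-2p\cdot q\\
&\ge\frac{H^2}N+\frac\lambda{N^2}|p|^2-CH|p|\ \ge\ \frac{H^2}{2N}+|p|^2
\end{align*}
for large $\lambda$. With $\lambda$ fixed, $|\nabla_\Gamma\psi|^2=|(1-\lambda g)p+\lambda gq|^2\le C(|p|^2+H^2)$. Hence, for small $\gamma$,
\[
\Pa e^{\gamma\psi}=\gamma e^{\gamma\psi}\bigl(\Pa\psi-\gamma|\nabla_\Gamma\psi|^2\bigr)\ge\frac{\gamma}{4N}H^2e^{\gamma\psi}.
\]
This proves the claim.

We now pass to a smooth solution by Perron's method. By \eqref{scale}, $|\Pa H^\gamma|\le CH^{2+\gamma}$. The equation $\Pa\omega=H^{2+\gamma}$ therefore has an ordered pair consisting of a smooth subsolution $c_1H^\gamma$ and a supersolution $C\omega_0\le C_1H^\gamma$. Let $\omega$ be the lower semicontinuous envelope of the infimum of all supersolutions on $\mathcal O$ that lie above $c_1H^\gamma$. It is a supersolution and lies between these two functions.

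On a small closed coordinate cylinder, replace $\omega$ by the solution with the same values on the parabolic boundary, obtained as an increasing limit of solutions with continuous data. By comparison, the result is a supersolution between $c_1H^\gamma$ and $\omega$, so it equals $\omega$. Thus $\omega$ is a smooth solution.

Finally, near a regular point $x$ close to $\Sing$, rescale space by $R(x)$ and time by $R(x)^2$. By \eqref{scale}, the rescaled $u$ has unit gradient at the origin and bounded derivatives of every order in a fixed ball. Take it as time coordinate, together with $N-1$ tangential variables. The rescaled $\Pa$ is then uniformly parabolic with uniformly smooth coefficients. Interior Schauder estimates give the last bound in \eqref{omega}.
\end{proof}

\subsection{Global errors}

We measure errors with a \emph{defining function}. This is a bounded Lipschitz function $U$ on $[0,\infty)\times\R^N$ such that
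\begin{itemize}
\item $K_t^\pm=\{\pm U(t,\cdot)\ge0\}$, and $|U|$ is bounded away from $0$ outside each neighborhood of $\M$;
\item near a regular point, $U$ is smooth and its spatial gradient $\nabla U$ does not vanish;
\item near a singular point, $U=\pm(u(x)-t)$.
\end{itemize}
The functions $\pm(u-t)$ of two charts agree near $\M$, because $\M$ determines $u$ and $K^+$ determines the sign. A defining function is obtained by patching them with the signed distance to $\Gamma_t$. Near $\M$ it is $C^1$, and $|U|$ is comparable to the Euclidean distance to $\M$ in $\R^{1+N}$.

\begin{theorem}\label{th:main}
Assume {\rm(A)}, and let $U$ be a defining function. There are $C,h_0>0$ such that, for $0<h<h_0$ and all $n\ge0$, every point $x$ of the symmetric difference $E_n\triangle K^+_{nh}$ satisfies
\begin{equation}\label{main}
|U(nh,x)|\le Ch\log\Bigl(2+\frac1{|\nabla U(nh,x)|+\sqrt h}\Bigr).
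\end{equation}
\end{theorem}
\begin{proof}
Fix $T$ such that $\M\subset\{t<T-1\}$, and work on $[0,T]$. Write $R=|\nabla U|$ and $\Nb=\{|U|<\eta\}$. By compactness we can choose $\eta$ and $R_0$ so small that $\Nb\subset\{t<T-1\}$ and the following hold.

On $\Nb\cap\{R<R_0\}$, we have $U=\pm(u-t)$ in a chart, on a neighborhood of fixed size of each point. Where in addition $R>0$, the function $\omega$ is defined as a function of $x$, satisfies \eqref{omega}, and is at least $1$.

On $\Nb\cap\{R\ge R_0/8\}$, the function $U$ has bounded derivatives of every order and
\begin{equation}\label{defect}
|U_t-F[U]|\le C_0|U|,
\end{equation}
since $U_t-F[U]$ is smooth there and vanishes on $\M$.

\medskip
\emph{Step 1: the barriers.}
Choose $\Lambda\ge2$ with $C_1\Lambda^{-\gamma}\le c_1/2$. Let $a$ and $b$ be large constants, fixed in Step 2, and let $h$ be small in terms of them. Define
\[
\ell=b\rho,\qquad\delta=\frac{6\Lambda\rho\ell}{c_1},\qquad\tau=ah\log(c_1\ell^{-\gamma})+c_1\delta.
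\]
Then $c_1\delta\le\tau\le Ch\log(1/h)$ and $\delta\ell^\gamma\le h$. Let $\zeta$ be smooth with values in $[0,1]$, equal to $1$ on $[0,R_0/2]$ and to $0$ on $[3R_0/4,\infty)$. On $\Nb$ set
\[
\chi=\zeta(R)\bigl(ah\log\omega+\delta\ell^\gamma\omega\bigr)\ge0,
\]
with $\chi=+\infty$ where $R=0$. The bounds on $\omega$ give
\begin{equation}\label{cross}
\chi\ge\tau\quad\text{if }R\le\ell,\qquad\qquad\chi\le\tau-3\Lambda\rho\ell\quad\text{if }R\ge\Lambda\ell.
\end{equation}

Fix $\sigma=\pm1$. On $\Nb$ define $w_1=\sigma U-\chi$ and
\[
w_2(t,x)=\max_{|y-x|\le\rho}\sigma U(t,y)-\tau\quad\text{if }R\le2\Lambda\ell,\qquad w_2=-\infty\quad\text{otherwise}.
\]
Let $W=\max(w_1,w_2)$ on $\Nb$, and $W=\sigma U$ outside $\Nb$. Since $R$ is Lipschitz, for large $b$ we have $w_2\le\sigma U+3\Lambda\rho\ell-\tau$. Together with \eqref{cross}, this shows that on $\Nb$
\begin{equation}\label{active}
W=w_2\quad\text{if }R\le\ell,\qquad\qquad W=w_1\quad\text{if }R\ge\Lambda\ell,
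\end{equation}
and
\begin{equation}\label{sandwich}
\sigma U-\min(\chi,\tau)\le W\le\sigma U.
\end{equation}

\medskip
\emph{Step 2: one step of the scheme.}
We claim that if $0<W(t+h,x)\le\eta/2$, then
\begin{equation}\label{step}
\Prob\bigl(W(t,x+\xi)\ge(1-C_0h)W(t+h,x)-C_2h^2\bigr)>\frac12,
\end{equation}
with $C_2$ independent of $h$. By \eqref{sandwich}, a neighborhood of $(t+h,x)$ of fixed size lies in $\Nb$. By \eqref{active}, one of the following three cases occurs at $(t+h,x)$.

\smallskip
\emph{Case 1: $R\ge R_0/4$.}
In a neighborhood of fixed size, $W=w_1$ differs from $\sigma U$ by $O(h)$ in $C^4$. Taylor's formula and \eqref{defect} give
\[
W(t,x)+hF[W](t,x)\ge(1-C_0h)W(t+h,x)-Ch^2.
\]
Theorem \ref{th:smooth}, with a fixed radius, yields \eqref{step}.

\smallskip
\emph{Case 2: $\ell\le R\le R_0/4$ and $W=w_1$.}
Here $\sigma U=\varsigma(u-t)$ with $\varsigma=\pm1$. On a ball $B(x,cR(x))$ the function $R$ stays between $R(x)/2$ and $2R(x)$, so $\zeta(R)=1$ and $\chi$ does not depend on time. Put $\varepsilon=ah+\delta(\ell/R(x))^\gamma$. We have $\Pa\log\omega\ge\Pa\omega/\omega$, so \eqref{omega} gives on this ball
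\[
\Pa\chi\ge c\,\varepsilon R^{-2},\qquad|D^k\chi|\le C\varepsilon R^{-k}\quad(1\le k\le4).
\]
These constants do not depend on $a$ or $b$. Moreover,
\[
\frac{\varepsilon}{R(x)^2}\le\frac{a}{100\,b^2\log(1/h)}+\frac{6\Lambda}{c_1b}.
\]
We fix $b$ so large that, for small $h$, the right side is below any constant needed in this case. Expanding $F$ around $\varsigma u$, we obtain at $x$
\[
F[\varsigma u-\chi]\ge-\varsigma+\Pa\chi-C\frac{\varepsilon^2}{R^4}\ge-\varsigma+\frac{c\,ah}{2R^2}.
\]
Theorem \ref{th:smooth} applies to $w_1(t,\cdot)$ with $r=cR(x)$ and with $M$ independent of $a$. With probability greater than $1/2$,
\[
w_1(t,x+\xi)\ge w_1(t,x)-\varsigma h+\Bigl(\frac{ca}2-C\Bigr)\frac{h^2}{R(x)^2}.
\]
We fix $a\ge2C/c$. Since $w_1(t,x)-\varsigma h=w_1(t+h,x)$ and $W\ge w_1$, we get \eqref{step}.

\smallskip
\emph{Case 3: $R\le\Lambda\ell$ and $W=w_2$.}
Again $\sigma U=\varsigma(u-t)$ in a chart. Let $y$ attain the maximum in $w_2(t+h,x)$, and put $s=u(y)$. Then $y\in K_s^\sigma$, so $\dist(x,K_s^\sigma)\le\rho$. By Theorem \ref{th:rough}, with probability greater than $1/2$ we have $|\xi|\le\rho$, and some $z\in K^\sigma_{s-h}$ satisfies $|z-x-\xi|\le\rho+h^2$. This $z$ lies in the chart and $\varsigma(u(z)-s+h)\ge0$. Therefore
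\[
\sigma U(t,z)\ge\varsigma(s-h-t)=\sigma U(t+h,y).
\]
Also $R(x+\xi)\le\Lambda\ell+C\rho\le2\Lambda\ell$. As $U$ is Lipschitz,
\[
w_2(t,x+\xi)\ge w_2(t+h,x)-Ch^2,
\]
and \eqref{step} follows.

\medskip
\emph{Step 3: iteration.}
Define $\beta_0=0$ and $(1-C_0h)\beta_{n+1}=\beta_n+C_2h^2$. Then $\beta_n\le Ch$ for $nh\le T$. Let $G_n=\{W(nh,\cdot)>\beta_n\}$. We have
\[
x\in G_{n+1}\quad\Longrightarrow\quad X^h\one_{G_n}(x)>\tfrac12.
\]
This is \eqref{step} if $W((n+1)h,x)\le\eta/2$. Otherwise, by \eqref{sandwich}, $G_n$ contains a ball of fixed radius centered at $x$.

Since $G_0\subset\{\sigma U(0,\cdot)>0\}$, induction in \eqref{scheme} shows that $G_n\subset E_n$ for $\sigma=1$, and that $G_n\cap E_n=\emptyset$ for $\sigma=-1$. By \eqref{sandwich}, if $x\in E_n\triangle K^+_{nh}$ then $(nh,x)\in\Nb$ and
\[
|U(nh,x)|\le Ch+\min(\chi,\tau).
\]
If $R\le h^{1/4}$, the bound $\tau\le Ch\log(1/h)$ gives \eqref{main}. If $R>h^{1/4}$, then $\delta(\ell/R)^\gamma\le Ch$, so $\chi\le Ch\log(2+1/R)$ and \eqref{main} follows again.

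In particular $E_n=K^+_{nh}=\emptyset$ for $T-1\le nh\le T$. Both sets remain empty at later times.
\end{proof}

The comparison between $|U|$ and the distance to $\M$ gives an intrinsic form of the result.

\begin{corollary}\label{cor:main}
Assume {\rm(A)}. For small $h$, all $n$, and all $x\in E_n\triangle K^+_{nh}$,
\[
\dist\bigl((nh,x),\M\bigr)\le Ch\log(1/h).
\]
If $J$ is a compact interval containing no singular time, then for small $h$ and $nh\in J$ the set $E_n\triangle K^+_{nh}$ lies within distance $C_Jh$ of $\Gamma_{nh}$.
\end{corollary}

Notice that $J$ may come after any number of singular times. The logarithmic error made near a singularity does not reduce the order at later regular times.

\section{Application to mean convex fronts}\label{sec:convex}

\subsection{Theoretical estimates}

Suppose that $\Gamma_0$ has positive mean curvature. Then $K_t^+=\{u\ge t\}$, where $u$ is the arrival time, defined on $K_0$ and vanishing on $\Gamma_0$ \cite{ES}. We use three known results.
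\begin{itemize}
\item The function $u$ is twice differentiable everywhere, with bounded second derivatives. It is smooth off its critical set, which has finite $(N-2)$-dimensional measure \cite{CM}.
\item At regular points, $|\nabla_\Gamma^kA|\le C_kH^{k+1}$ for all $k\ge0$ \cite[Theorems 1.5 and 1.8]{HK}.
\item The integral of $H^2$ over the regular part of the flow is at most the area of $\Gamma_0$ \cite{MS}.
\end{itemize}

The curvature bounds imply \eqref{scale}. Indeed, $\nabla u=-\nu/H$ and $\nu\cdot\nabla=-H^{-1}\partial_t$. The evolution equations express the time derivatives of $\nu$ and $\nabla_\Gamma^kA$ as polynomials in covariant derivatives of $A$, homogeneous under scaling. Thus (A) holds.

Define the numerical arrival time by
\[
u_h(x)=h\,\#\{n\ge1:x\in E_n\}.
\]

\begin{corollary}\label{cor:convex}
Let $K_0\subset\R^N$ be a smooth compact domain whose boundary has positive mean curvature. For small $h$ and all $x\in K_0$,
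\begin{equation}\label{arrival}
|u_h(x)-u(x)|\le Ch\log\Bigl(2+\frac1{|\nabla u(x)|+\sqrt h}\Bigr).
\end{equation}
In particular,
\[
\|u_h-u\|_{L^\infty(K_0)}\le Ch\log(1/h),\qquad\|u_h-u\|_{L^p(K_0)}\le C_ph\quad(p<\infty).
\]
\end{corollary}
\begin{proof}
Extend $u$ smoothly across $\Gamma_0$, with negative values. After a modification away from $\M$, the function $u-t$ is a defining function. By Theorem \ref{th:main}, the conditions $x\in E_n$ and $nh\le u(x)$ are equivalent unless $|u(x)-nh|$ is bounded by the right side of \eqref{arrival}. Counting the indices $n$ proves \eqref{arrival}.

The critical set has measure zero, and the coarea formula gives
\[
\int_{K_0}\frac{\der x}{|\nabla u|}=\int_0^\infty\!\!\int_{\Gamma_t}H^2<\infty.
\]
Hence $\log(2+1/|\nabla u|)$ belongs to every $L^p(K_0)$ with $p<\infty$.
\end{proof}

\subsection{Illustration: the shrinking sphere}

Let $K_0$ be the unit ball and $m=N-1$. Then $u=(1-|x|^2)/(2m)$ and $|\nabla u|=|x|/m$. For the circle at a fixed time before extinction, the optimality of the first order is due to Ishii \cite{Ishii}. We follow the error down to the scale $\sqrt h$.

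\begin{theorem}\label{th:ball}
There is $C$, depending only on $N$, such that for small $h$ and $C\sqrt h\le|x|\le1$,
\[
\Bigl|u(x)-u_h(x)-\frac{h}{3(N-1)}\log\frac1{|x|}\Bigr|\le Ch.
\]
\end{theorem}
\begin{proof}
The heat flow of a ball is radially decreasing, so each $E_n$ is a centered ball or is empty. Suppose one step sends the radius $1$ to $r$. Theorem \ref{th:smooth}, applied to $\pm|x|^2$, gives $1-r=mh+O(h^2)$.

Put $q=|\xi'|^2$ and
\[
f=\sqrt{1-q}-r=1-r-\frac q2-\frac{q^2}8+O(q^3),
\]
discarding the exponentially unlikely event $q>1/2$. Up to exponentially small terms, $r$ is determined by $\E\,\Phi(f/\sqrt{2h})=1/2$. Expanding $\Phi$ to third order gives
\[
\E f-\frac{\E f^3}{12h}=O(h^3).
\]
We have $\E q=2mh$, $\E q^2=4m(m+2)h^2$ and $\E(q-2mh)^3=64mh^3$. Hence $\E f^3=-8mh^3+O(h^4)$, and
\[
1-r=mh+\Bigl(\frac{m(m+2)}2-\frac{2m}3\Bigr)h^2+O(h^3).
\]
Thus $1-r^2=2mh+\frac{2m}3h^2+O(h^3)$.

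By scaling, the squared radii $y_n$ of the sets $E_n$ satisfy, as long as $y_n\ge Ch$,
\[
y_n-y_{n+1}-\frac h3\log\frac{y_n}{y_{n+1}}=2mh+O(h^3/y_n^2).
\]
In this range $y_n$ decreases by at least $mh$ at each step, so the remainders add up to $O(h)$. Summation gives
\[
1-y_n+\frac h3\log y_n=2mnh+O(h).
\]
It remains to take $n$ with $y_{n+1}<|x|^2\le y_n$, for which $u_h(x)=nh$.
\end{proof}

Taking $|x|$ of order $\sqrt h$ shows that the uniform error is at least $h\log(1/h)/(6(N-1))-Ch$. The bounds \eqref{main} and \eqref{arrival} are therefore optimal up to the constant, in every dimension.

\section{Application to flows with neck singularities}\label{sec:neck}

We now drop mean convexity of the initial set, and take $N\ge3$. A singular point of the outer flow, the boundary of the track of $K^+$, is \emph{spherical} if its tangent flow is a shrinking round sphere of multiplicity one. It is a \emph{neck} if its tangent flow is a shrinking round cylinder $S^{N-2}\times\R$ of multiplicity one.

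\subsection{Structure of the flow}

Suppose that all singular points are of these two types. The following was proved by Choi, Haslhofer and Hershkovits \cite{CHH} for $N=3$, and by the same authors with White \cite[Section 1.3]{CHHW} for all $N\ge3$.
\begin{itemize}
\item[(i)] The outer flow, the inner flow and the level set flow $\Gamma_t$ coincide.
\item[(ii)] Each neck point has a neighborhood $I\times B$ in which, for one choice of $\sigma$,
\[
K^\sigma_{t_2}\cap B\subset K^\sigma_{t_1}\setminus\Gamma_{t_1}\qquad\text{whenever }t_1<t_2.
\]
\item[(iii)] Let $\epsilon>0$. At each regular point close enough to a neck point, $H\ne0$. The flow rescaled there by $|H|$ is $\epsilon$-close in $C^{\lfloor1/\epsilon\rfloor}$, on $B(0,1/\epsilon)\times(-\epsilon^{-2},0]$, to a shrinking sphere, a shrinking cylinder, a bowl soliton or an ancient oval.
\end{itemize}

These four models are mean convex and uniformly noncollapsed, so the estimates of \cite{HK} apply to them. Combining (iii) with interior estimates, we obtain the following. Each regular point near a neck is the center of a backward parabolic ball of radius $c/|H|$, in which the flow is smooth and $|\nabla_\Gamma^kA|\le C_k|H|^{k+1}$. Here $H$ is evaluated at the center.

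\subsection{Theoretical estimates}

\begin{theorem}\label{th:neck}
If every singular point is spherical or a neck, then {\rm(A)} holds. Hence Theorem \ref{th:main} and Corollary \ref{cor:main} apply.
\end{theorem}
\begin{proof}
Shortly before a spherical singularity, one component of $\Gamma_t$ is a smooth strictly convex hypersurface. The rest of the flow keeps a positive distance from it. So (A) holds near this point by Section \ref{sec:convex}.

Let $(t_0,x_0)$ be a neck point, and take $t_-<t_0<t_+$ in $I$. By (ii), a smaller ball around $x_0$ is contained in $K^\sigma_{t_-}\setminus\Gamma_{t_-}$ and misses $K^\sigma_{t_+}$. On this ball define
\[
u(x)=\max\{t\in[t_-,t_+]:x\in K_t^\sigma\}.
\]
The track of $K^\sigma$ is closed, and the sets $K_t^\sigma\setminus\Gamma_t$ are open. So (ii) shows that $u$ is continuous, with $K_t^\sigma=\{u\ge t\}$ and $K_t^{-\sigma}=\{u\le t\}$.

At regular points, $u$ is smooth with $|\nabla u|=1/|H|$. The curvature bounds give \eqref{scale} as in Section \ref{sec:convex}. It remains to show that $u\in C^{1,1}$, with zero gradient at singular points.

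Let $x$ correspond to a singular point. If regular points $x_j\to x$ had bounded $|H|$, their backward parabolic balls would give a curvature bound near $x$ up to time $u(x)$. This is impossible at a neck or a spherical point. Thus $\nabla u$, extended by zero on the singular points, is continuous. It is Lipschitz by \eqref{scale} with $k=2$.

Finally, consider the tracks rescaled parabolically by a factor $1/r$ around $(u(x),x)$. As $r\to0$ they converge locally, in the Hausdorff sense and along subsequences, to a shrinking sphere or cylinder. Such a limit misses the closed unit ball at the times $-2$ and $1$. Since $u$ is continuous, $|u-u(x)|\le2r^2$ on $B(x,r)$ for small $r$. Hence $u$ is differentiable at $x$ with zero gradient, and $u\in C^{1,1}$.
\end{proof}

Every smooth closed embedded surface in $\R^3$ is a $C^\infty$ limit of surfaces whose flows have only spherical and neck singularities. This is the combined result of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS,CCS} and of Bamler and Kleiner \cite{BK}.

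\begin{corollary}
For a $C^\infty$-dense set of smooth closed embedded surfaces in $\R^3$, the scheme \eqref{scheme} satisfies \eqref{main} and the estimates of Corollary \ref{cor:main} for all times.
\end{corollary}

\section{Concluding remarks}

We have determined the order of the thresholding scheme through singularities with mean convex neighborhoods. It is $h$ away from the singular set and $h\log(1/h)$ uniformly. The logarithm has a simple origin. Each dyadic range of curvatures between $1$ and $h^{-1/2}$ contributes a time lag of order $h$, and Theorem \ref{th:weight} shows that these lags add up without being amplified. That theorem does not involve the scheme, so it may be useful for other monotone approximations.

The constants depend on the flow and are not explicit. We have not treated spatial discretization or a reaction of finite stiffness. Singularities without a mean convex neighborhood, such as conical ones, are also outside the scope of the proof.

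\appendix

\section{The inequality for the inscribed radius}\label{app}

We prove the properties of $\mu$ used in Theorem \ref{th:weight}. The two-point method is due to Andrews \cite{Andrews}, its viscosity form to \cite{ALM}, and the gradient term to Brendle \cite{Brendle}; see also \cite{Langford}. We give the argument because our flow is not smooth everywhere.

\paragraph{Semicontinuity.}
By the definition of $\mu$,
\[
\mu(x)=\sup\bigl\{Z(x,y):y\ne x,\ u(y)\le u(x)\bigr\},\qquad Z(x,y)=\frac{2\langle x-y,\nu(x)\rangle}{|x-y|^2}.
\]
Let $x_j\to x$, and choose nearly optimal points $y_j$. They stay within distance $CR(x_j)$ of $x_j$, so we may assume $y_j\to y$. If $y\ne x$, then $\lim Z(x_j,y_j)=Z(x,y)\le\mu(x)$. If $y=x$, Taylor's formula for $u$ gives $\limsup Z(x_j,y_j)\le\kappa_1\le\mu(x)$, where $\kappa_1$ is the largest principal curvature at $x$. Thus $\mu$ is upper semicontinuous. Taking $x_j=x$ shows that either the supremum is attained at some $y\ne x$, or $\mu(x)=\kappa_1$.

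Now let $\phi$ touch $\mu$ from above at $x$, and put $t=u(x)$. Let $e_i$ be principal directions at $x$, with curvatures $\kappa_i$, and write $\phi_i$ for the derivatives of $\phi$ in these directions. Since $H>0$,
\begin{equation}\label{pinch}
0\le\mu-\kappa_i\le N\mu.
\end{equation}
Let $B(c,r)$ be the inscribed ball, with $r=1/\mu$.

\paragraph{First case: the ball has a second contact point $y$.}
Then $u(y)=t$. By (B),
\[
u(z)\ge t+\frac{r^2-|z-c|^2}{2(N-1)}\qquad\text{for }z\in B(c,r).
\]
Hence $\nabla u(y)\ne0$, and the flow is smooth near $y$ as well. Put $s=|x-y|$, $w=(x-y)/s$ and $w_i=\langle w,e_i\rangle$. The front is tangent to the ball at $x$ and at $y$, so the vectors $e_i-2w_iw$ form an orthonormal tangent frame at $y$. We use normal coordinates for these two frames.

For pairs of nearby points on the same front, the function
\[
\Xi=\tfrac12\phi(x)|x-y|^2-\langle x-y,\nu(x)\rangle
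\]
is nonnegative, and it vanishes at the given pair. The condition $\partial_{x_i}\Xi=0$ reads
\begin{equation}\label{first}
\phi_i=-2(\mu-\kappa_i)w_i/s.
\end{equation}

Let $\mathcal D=\partial_t-\sum_i(\partial_{x_i}+\partial_{y_i})^2$. We have
\[
\mathcal D(x-y)=0,\qquad(\partial_{x_i}+\partial_{y_i})(x-y)=2w_iw,\qquad(\partial_t-\Delta_\Gamma)\nu=|A|^2\nu.
\]
Therefore, at the minimum,
\[
0\ge\mathcal D\Xi=\frac{s^2}2\bigl(\partial_t\phi-\Delta_\Gamma\phi-|A|^2\phi\bigr)-4\sum_i(\mu-\kappa_i)w_i^2-4s\sum_i\phi_iw_i.
\]
By \eqref{first} and \eqref{pinch},
\[
\partial_t\phi-\Delta_\Gamma\phi-|A|^2\phi\le-\frac8{s^2}\sum_i(\mu-\kappa_i)w_i^2\le-\frac{2|\nabla_\Gamma\phi|^2}{N\mu},
\]
which is \eqref{brendle}.

\paragraph{Second case: $\mu=\kappa_1$.}
The tensor $S=\phi\,\mathrm{Id}-A$ is nonnegative near the point, and $Se_1=0$ at the point. The first order condition and the Codazzi equations give
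\[
\phi_i=\nabla_iA_{11}=\nabla_1A_{i1}.
\]
Along the geodesic of $\Gamma_t$ leaving $x$ in the direction $e_1$, the function $|\cdot-c|^2-r^2$ is nonnegative and vanishes to second order. Its third derivative, $-2r\nabla_1A_{11}$, must therefore vanish. Thus $\phi_1=0$.

Extend $e_1$ to a tangent field $Y$ such that, at the point,
\[
\nabla_1Y=\frac1{N\mu}\sum_{i\ne1}\phi_ie_i,\qquad\nabla_kY=0\quad(k\ne1).
\]
The function $S(Y,Y)$ has a minimum there. Using $(\nabla_t-\Delta_\Gamma)A=|A|^2A$, we obtain
\begin{align*}
0&\ge(\partial_t-\Delta_\Gamma)\bigl[S(Y,Y)\bigr]\\
&=\partial_t\phi-\Delta_\Gamma\phi-|A|^2\phi+\frac4{N\mu}\sum_i\phi_i^2-\frac2{(N\mu)^2}\sum_i(\mu-\kappa_i)\phi_i^2.
\end{align*}
With \eqref{pinch}, this is again \eqref{brendle}.

\end{document}
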